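\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\sS}{{\mathbb S}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
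\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ev}{\operatorname{ev}}

\title[Number of physical measures of smooth flows]
{On the number of physical measures of smooth flows without a
dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The finiteness of physical measures on Lorenz-like attracting sets is
usually derived from an invariant splitting. We show that, for
$C^\infty$ flows, Lyapunov exponents suffice. For every
three-dimensional flow, with arbitrary equilibria, and every $\chi>0$,
finitely many SRB measures attract almost all points with exponent at
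least $\chi$. The number of disjoint attractors carrying these
measures is bounded uniformly over compact families of vector fields.
These are special cases of results valid in every dimension under a
gap condition, which is automatic in codimension one and for
Hamiltonian flows. We thereby answer two finiteness questions of Ben
Ovadia and Burguet, one positively and one negatively.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equations published by Lorenz \cite{Lo} in 1963 are the standard
example of a flow whose trajectories are unpredictable one by one and
yet have well defined statistics. For the classical parameters this is
a theorem. Tucker \cite{Tu} showed that there is an attractor which is
singular-hyperbolic in the sense of \cite{MPP}, and such attractors
carry a physical measure \cite{APPV}. For many other parameters, and
for many other flows met in applications, no invariant splitting is
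available. All that one observes is a positive Lyapunov exponent.

Recall that the \emph{basin} of an invariant probability measure $\mu$
of a flow $\phi_t$ on a compact manifold $M$ is the set
\[
B(\mu)=\Big\{x\in M:\ \frac1t\int_0^t\delta_{\phi_sx}\,ds
\longrightarrow\mu\text{ weakly as }t\to+\infty\Big\},
\]
and that $\mu$ is \emph{physical} when $B(\mu)$ has positive volume.
Two conjectures have guided the subject. Palis \cite{Pa} proposed that
a typical system has finitely many physical measures, which attract
almost every point. Viana \cite{Vi} proposed that nonzero Lyapunov
exponents almost everywhere force such measures to exist.

For flows with equilibria, finiteness has been obtained under partial
hyperbolicity. It holds on sectional-hyperbolic attracting sets
\cite{Ar21}. It also holds under non-uniform sectional expansion
combined with a condition on the recurrence to the equilibria
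\cite{ASS,AS}. Araujo \cite{Ar} then asked \emph{how many} physical
measures there are. He proved that a connected singular-hyperbolic
attracting set of a $3$-flow has at most twice as many singular
physical measures as Lorenz-like equilibria, and conjectured that their
number is upper semicontinuous.

Without an invariant splitting, the main results concern $C^\infty$
diffeomorphisms. On surfaces, Burguet \cite{Bu} proved that almost
every point with a positive exponent lies in the basin of an SRB
measure; see also \cite{BCS2}. By Buzzi, Crovisier and Sarig
\cite{BCS}, only finitely many of these measures have entropy above a
given positive number. Their proof relies on the topology of the
plane. Ben Ovadia and Burguet \cite{BOB} extended the statement on
basins to all dimensions, and left finiteness open, even in
codimension one \cite[\S\S1.2.2--1.2.3]{BOB}. For $3$-flows with
equilibria, Li and Liu \cite{LL} recently proved finiteness of measures
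of maximal entropy, and of equilibrium states of potentials of small
variation. Semicontinuity results for measures of maximal entropy in
higher dimensions appear in \cite{BLT}.

In this work we prove finiteness of physical measures for smooth flows
in any dimension, with no invariant splitting and no hypothesis on the
equilibria. We also bound the number of attractors which carry these
measures, uniformly for all nearby vector fields.

\subsection{Definitions and statements of results}

Throughout, $M$ is a closed Riemannian manifold of dimension $d\ge3$
with volume $\Leb$, and $\X^\infty(M)$ is the space of $C^\infty$
vector fields with the $C^\infty$ topology. The flow of
$G\in\X^\infty(M)$ is $\phi_t$. The zeros of $G$ may be degenerate and
need not be isolated. We fix an integer $1\le k\le d-2$.

\subsubsection{Lyapunov exponents and SRB measures}

We write $\lambda_1(\mu)\ge\dots\ge\lambda_d(\mu)$ for the Lyapunov
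exponents of an ergodic measure $\mu$. One of them vanishes unless
$\mu$ sits on an equilibrium. We call $\mu$ \emph{hyperbolic of
unstable index $k$} if it does not sit on an equilibrium and
\[
\lambda_k(\mu)>0=\lambda_{k+1}(\mu)>\lambda_{k+2}(\mu).
\]
An ergodic measure with a positive exponent is \emph{SRB} if its
conditional measures on the strong-unstable manifolds $W^{uu}(y)$ are
absolutely continuous. Ergodic hyperbolic SRB measures are physical
\cite{PS}.

To measure expansion in $k$ directions at an arbitrary point, we use
the exponent introduced in \cite{BOB}. For $T>0$ put
\begin{align*}
A_T(x)&=\log\max_{0\le j<k}\|\wedge^jD\phi_T(x)\|\ \ge0,\\
\lambda_{k,T}(x)&=\limsup_{t\to+\infty}\frac1t\Big(
\log\|\wedge^kD\phi_t(x)\|-\frac1T\int_0^tA_T(\phi_sx)\,ds\Big),
\end{align*}
where $\|\wedge^0\cdot\|=1$. For $k=1$ we have $A_T=0$, and we recover
the usual upper exponent
\[
\lambda(x)=\limsup_{t\to+\infty}\frac1t\log\|D\phi_t(x)\|.
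\]
For an ergodic $\mu$, the function $\lambda_{k,T}$ is almost everywhere
equal to
\begin{equation}\label{eq:lkT}
\lambda_{k,T}(\mu)=\sum_{i\le k}\lambda_i(\mu)-\frac1T\int A_T\,d\mu
\ \le\ \lambda_k(\mu).
\end{equation}
If $\lambda_k(\mu)>0$, then $\lambda_{k,T}(\mu)\to\lambda_k(\mu)$ as
$T\to\infty$, by the subadditive ergodic theorem.

Given $T>0$, a compact set $K\subset M$ and $\chi>0$, we denote by
$\cP_\chi(G)$ the set of ergodic hyperbolic SRB measures $\mu$ of
unstable index $k$ with $\supp\mu\subset K$ and
$\lambda_{k,T}(\mu)\ge\chi$.

\subsubsection{The gap condition}

We say that $G$ satisfies the \emph{gap condition} $(H_k)$ on $K$ if
every ergodic measure $\mu$ supported in $K$, with positive entropy and
$\lambda_k(\mu)>0$, has $\lambda_{k+2}(\mu)<0$. Such a measure is then
hyperbolic of unstable index $k$.

The condition always holds when $d=k+2$, in particular for all
$3$-flows. It also holds for Hamiltonian flows with $k+1$ degrees of
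freedom, and for flows which contract $(k+2)$-dimensional volumes; see
Lemma~\ref{le:gap}.

\subsubsection{Skeletons}

Let $\cO$ be a hyperbolic periodic orbit whose stable manifold
$W^s(\cO)$ has codimension $k$. A measure $\mu\in\cP_\chi(G)$ is
\emph{linked} to $\cO$ if $W^{uu}(y)$ has a transverse intersection
with $W^s(\cO)$ for $\mu$-a.e.\ $y$. Since these leaves lie in
$\supp\mu$, this implies $\cO\subset\supp\mu$. A \emph{skeleton} for
$\cP_\chi(G)$ is a finite set $\Gamma$ of such orbits with the property
that every measure in $\cP_\chi(G)$ is linked to one of them. The term
is borrowed from the partially hyperbolic theory of \cite{DVY}.

\subsubsection{Statements of the results}

\begin{maintheorem}\label{mthm:finite}
Let $G\in\X^\infty(M)$ satisfy $(H_k)$ on a compact set $K$, and let
$\chi,T>0$. Then $\cP_\chi(G)$ is finite. Moreover, Lebesgue almost
every point $x$ whose forward orbit lies in $K$ and which satisfies
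$\lambda_{k,T}(x)\ge\chi$ belongs to the basin of a measure in
$\cP_\chi(G)$.
\end{maintheorem}

In \cite{Ar} the physical measures are counted by means of the
equilibria whose stable manifolds they cross. In our setting a skeleton
plays this role, and it survives perturbation.

\begin{maintheorem}\label{mthm:skeleton}
Under the assumptions of Theorem~\ref{mthm:finite}:
\begin{enumerate}
\item $\cP_\chi(G)$ has a skeleton consisting of at most
$\#\cP_\chi(G)$ orbits;
\item if $\Gamma$ is a skeleton for $\cP_\chi(G)$, then its hyperbolic
continuation is a skeleton for $\cP_\chi(G')$, for every $G'$ in a
neighborhood of $G$ in $\X^\infty(M)$.
\end{enumerate}
In particular, for $G'$ near $G$, any family of measures in
$\cP_\chi(G')$ with pairwise disjoint supports has at most
$\#\cP_\chi(G)$ elements.
\end{maintheorem}

In dimension three no hypothesis is left. Call a compact invariant set
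$\Lambda$ a \emph{$\chi$-chaotic attractor} if the points $x$ with
$\omega(x)\subset\Lambda$ and $\lambda(x)\ge\chi$ form a set of
positive volume. We require neither transitivity nor a trapping
region.

\begin{maincorollary}\label{mcor:three}
Let $d=3$ and $\chi>0$.
\begin{enumerate}
\item For every $G\in\X^\infty(M)$, almost every $x$ with
$\lambda(x)>0$ is in the basin of an ergodic hyperbolic SRB measure
$\mu$ with $\lambda_1(\mu)=\lambda(x)$. Only finitely many ergodic SRB
measures have $\lambda_1(\mu)\ge\chi$.
\item The vector fields which have an ergodic SRB measure with
$\lambda_1(\mu)\ge\chi$ form a closed subset of $\X^\infty(M)$.
\item For every compact set $\cK\subset\X^\infty(M)$ there is
$N=N(\cK,\chi)$ such that no $G\in\cK$ has more than $N$ pairwise
disjoint $\chi$-chaotic attractors.
\end{enumerate}
\end{maincorollary}

For a diffeomorphism $f$ and an integer $p\ge1$, let
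$\lambda_{k,p}(x)$ be defined as above, with $f^n$ in place of $\phi_t$
and a sum in place of the integral. The next statement gives the
codimension one finiteness hoped for in \cite[\S1.2.3]{BOB}. As in the
known case of surfaces, it holds above each positive threshold.

\begin{maincorollary}\label{mcor:diffeo}
Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold of
dimension $k+1$, or a $C^\infty$ symplectic diffeomorphism of a closed
manifold of dimension $2k$. For all $p\ge1$ and $\chi>0$, the basins of
finitely many ergodic hyperbolic SRB measures cover
$\{\lambda_{k,p}\ge\chi\}$ up to a set of zero volume.
\end{maincorollary}

We also obtain Conjecture~1 of \cite{Ar} in the $C^\infty$ category, in
all dimensions. We refer to \cite{Ar} for the definition of
sectional-hyperbolicity.

\begin{maincorollary}\label{mcor:sectional}
Let $U$ be a trapping region for a sectional-hyperbolic attracting set
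of $G\in\X^\infty(M)$. The number of ergodic physical measures
supported in $U$ is upper semicontinuous at $G$ in $\X^\infty(M)$. So
is the number of those whose support contains an equilibrium.
\end{maincorollary}

We make some comments on these statements.
\begin{enumerate}
\item After multiplication by a cut-off function,
Corollary~\ref{mcor:three} applies to the bounded orbits of any smooth
flow in $\RR^3$. This includes the Lorenz equations for \emph{all}
values of the parameters.

\item In the same way, item (3) gives a bound in the spirit of
Hilbert's sixteenth problem. There is $N(n,R,\chi)$ such that a
polynomial vector field in $\RR^3$, of degree at most $n$ and with
coefficients bounded by $R$, has at most $N(n,R,\chi)$ pairwise
disjoint $\chi$-chaotic attractors in the ball of radius $R$.

\item Consider a compact regular energy level of a $C^\infty$
Hamiltonian with $k+1$ degrees of freedom, for instance a geodesic
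flow. Theorem~\ref{mthm:finite} says that $\{\lambda_{k,T}\ge\chi\}$
consists of finitely many ergodic components of the Liouville measure.

\item The threshold $\chi>0$ is necessary, and
Corollary~\ref{mcor:three} fails in dimension four; see
Subsection~\ref{sec:sharp}. Some restriction on smoothness is also
necessary, already for the existence of SRB measures \cite{Bu20,Bu}.
\end{enumerate}

It is asked in \cite[\S1.2.2]{BOB} whether finitely many SRB measures
suffice for the points whose positive and negative exponents are all
bounded away from zero. They do not, so $(H_k)$ cannot be replaced by a
hypothesis of that kind.

\begin{maintheorem}\label{mthm:example}
There is a $C^\infty$ diffeomorphism of $\TT^2\times\sS^2$ with
infinitely many ergodic SRB measures, each having one exponent larger
than $1/3$ and three exponents smaller than $-1/3$.
\end{maintheorem}

\subsubsection{Strategy of the proof}

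We cut the iterates of a $k$-dimensional disk into pieces of bounded
geometry, and show that a typical expanding point often lies in a piece
of definite volume. This use of Yomdin's theory \cite{Yo,Gr} comes from
\cite{Bu,BOB}. The conclusion of Theorem~\ref{mthm:finite} about basins
is the counterpart for flows of the theorems on basins in those papers.

In \cite{BOB} the pieces do not carry a compact family of densities.
Our main technical step, Lemma~\ref{le:subdivision}, provides an exact
partition in which both the pieces \emph{and their densities} belong to
one compact set. This set is the same for all nearby vector fields. We
can then take limits along sequences of SRB measures, even of different
flows. The gap condition makes the limit hyperbolic, and a Hopf
argument like the one in \cite{ABV} replaces the planar topology of
\cite{BCS}. We use a time-$p$ map throughout, never a cross-section,
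and so the equilibria need no separate treatment.

\subsection{Possible extension of the results}

Our results say nothing about points with zero exponents. They also
leave the following questions open.

\subsubsection{Explicit bounds}
The number $N(n,R,\chi)$ is obtained by compactness.

\begin{question}
How fast does the best possible $N(n,R,\chi)$ grow as $\chi\to0$?
\end{question}

\subsubsection{Measures with overlapping supports}
Theorem~\ref{mthm:skeleton} does not bound, uniformly in $G'$, the
number of measures linked to a single orbit. In the
sectional-hyperbolic case that number is at most one.

\begin{question}
For which $3$-flows is $G\mapsto\#\cP_\chi(G)$ locally bounded?
\end{question}

\subsection{Organization of the text}

Section~\ref{sec:examples} presents the examples and proves
Theorem~\ref{mthm:example}. Section~\ref{sec:bound} proves the other
results, assuming Lemma~\ref{le:subdivision}. That lemma is proved in
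Section~\ref{sec:subdivision}, which is independent of the rest.

\section{Description of classes of examples}\label{sec:examples}

\subsection{Flows satisfying the gap condition}

\begin{lemma}\label{le:gap}
Condition $(H_k)$ holds on $K$ in each of the following cases:
\begin{enumerate}[(a)]
\item $d=k+2$;
\item for some $t>0$, $\|\wedge^{k+2}D\phi_t\|<1$ on the maximal
invariant subset of $K$;
\item $M$ is a regular energy level of a Hamiltonian with $k+1$ degrees
of freedom, or the flow is the suspension of a symplectic
diffeomorphism in dimension $2k$;
\item the maximal invariant subset of $K$ has a dominated splitting
$E^s\oplus E^{cu}$, with $E^s$ uniformly contracted and
$\dim E^{cu}=k+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), Ruelle's inequality for the reversed flow shows that a
measure of positive entropy has $\lambda_d<0$. In case (b) we have
$\lambda_1+\dots+\lambda_{k+2}<0$. In case (c) we have $d=2k+1$ and the
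exponents are symmetric about zero, so $\lambda_{k+2}=-\lambda_k$. In
case (d), $\lambda_{k+2}$ is an exponent along $E^s$.
\end{proof}

\subsection{The threshold and the dimension}\label{sec:sharp}

Take a compactly supported vector field in $\RR^3$ having a suspended
Plykin attractor, as in \cite[\S2.1]{Ar}. Place copies of it in
disjoint balls which shrink to a point, and multiply them by constants
tending to zero fast enough. The sum is a $C^\infty$ vector field with
infinitely many hyperbolic attractors. Their positive exponents tend to
zero.

Next, take the product of a transitive Anosov $3$-flow, with SRB
measure $\mu$, and a $C^\infty$ flow on the circle with infinitely many
hyperbolic sinks $z_n$. The measures $\mu\times\delta_{z_n}$ are
ergodic, hyperbolic and SRB, and they all have the same positive
exponent. Thus Corollary~\ref{mcor:three} fails for $d=4$.

\subsection{Infinitely many SRB measures with exponents far from zero}

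\begin{proof}[Proof of Theorem~\ref{mthm:example}]
We use an explicit form of Newhouse's mechanism for producing sinks
near a homoclinic tangency \cite{Ne}. Choose a $C^\infty$ function
$b:\RR\to\RR$ which, for every $n\ge20$, is equal near $1/n$ to the
constant
\[
b_n=2^{-n}(1+1/n)-8^{-n}(1-1/n).
\]
It exists because $b_n$ decays exponentially, while the gaps between
the points $1/n$ decay polynomially. Define
\begin{align*}
h(u,s)&=(2u,\,s/8)&&\text{for }|u|\le3/5,\ |s|\le6/5,\\
h(1+\xi,s)&=(s+b(\xi),\,1-\xi)&&\text{for }|\xi|,|s|\le1/10.
\end{align*}
These are orientation preserving embeddings of two disjoint rectangles,
and their images are disjoint. Hence they extend to a $C^\infty$
diffeomorphism $h$ of $\sS^2$.

The point $z_n=(1+1/n,\,8^{-n}(1-1/n))$ is mapped to
$(2^{-n}(1+1/n),\,1-1/n)$. It returns to $z_n$ after $n$ further
iterates of the linear map, and
\[
Dh^{n+1}(z_n)=\begin{pmatrix}0&2^n\\-8^{-n}&0\end{pmatrix}.
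\]
The eigenvalues are $\pm i2^{-n}$. So $z_n$ is a sink, with both
exponents equal to $-\frac n{n+1}\log2<-\frac13$.

Let $f$ be the product of the toral automorphism
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $h$.
The product of Lebesgue measure and the uniform measure on the orbit of
$z_n$ is SRB. It is ergodic, since the automorphism is mixing. Its two
remaining exponents are $\pm\log\frac{3+\sqrt5}2$.
\end{proof}

\section{The bound on the number of ergodic physical measures}
\label{sec:bound}

We embed $M$ isometrically in some $\RR^{d'}$ and write $Q=(0,1)^k$.
For a map $F$ defined on $Q$, we put
$[F]_r=\max_{1\le|\alpha|\le r}\sup_Q|\partial^\alpha F|$. For
$\gamma:Q\to M$, we denote by $J\gamma=\|\wedge^kD\gamma\|$ its
$k$-dimensional Jacobian.

\subsection{Preliminaries from Pesin theory}

There is a flow-invariant Borel set $\cR$, of full measure for every
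invariant probability, with the following property. For $y\in\cR$, the
forward and the backward time averages converge to the same ergodic
measure $\mu_y$, and $y$ is Lyapunov regular with the exponents of
$\mu_y$. We write $\cR_\mu=\{y\in\cR:\mu_y=\mu\}$, and $E^u_y$, $E^s_y$
for the sums of the Oseledets spaces with positive and negative
exponents. We set
\[
W^{uu}(y)=\Big\{y':\limsup_{t\to+\infty}\frac1t
\log\dist(\phi_{-t}y,\phi_{-t}y')<0\Big\}.
\]

We may choose $\cR$ so that the following facts hold. They are
statements about the diffeomorphism $\phi_1$ in which zero exponents
are allowed. See \cite{Ru,PS,LY} and \cite[Chapters 7--9]{BP}, and
\cite[\S2]{LuY} for a summary in the setting of flows with equilibria.

\begin{enumerate}[(P1)]
\item For $y\in\cR$, the set $W^{uu}(y)$ is an injectively immersed
$C^\infty$ manifold tangent to $E^u_y$. The leaf distance between any
two of its points tends to zero under the backward flow. If $y\in X$
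and the diameter of $\phi_{-t}X$ tends to zero exponentially, then $X$
lies in a compact embedded disk of $W^{uu}(y)$.

\item For hyperbolic $\mu$, the set $\cR_\mu$ is a countable union of
Pesin blocks. On each block the local strong-stable manifolds have
uniform size and vary continuously in the $C^1$ topology. Their
holonomy from a transverse $C^2$ disk to any sufficiently $C^2$-close
disk is absolutely continuous, with Jacobian uniformly bounded away
from $0$ and $\infty$.

\item Let $\mu$ be ergodic and hyperbolic of unstable index $k$. Call a
Borel set \emph{leafwise null} if it has zero $k$-volume in
$W^{uu}(y)$ for every $y\in\cR_\mu$. Then $\mu$ is SRB if and only if
it gives zero mass to all leafwise null sets. In that case, for
$\mu$-a.e.\ $y$, the leaf $W^{uu}(y)$ lies in $\supp\mu$, and almost
every point of the leaf belongs to $\cR_\mu$.
\end{enumerate}

The next result is Katok's closing theorem \cite{Ka}, in its version
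for flows with equilibria; see \cite{LLL,LL}. It is used only for item
(1) of Theorem~\ref{mthm:skeleton} and the consequences of that item.

\begin{theorem}\label{thm:katok}
Let $\mu$ be an ergodic hyperbolic measure of unstable index $k$. There
is a hyperbolic periodic orbit $\cO$, with $W^s(\cO)$ of codimension
$k$, such that $W^{uu}(y)$ has a transverse intersection with
$W^s(\cO)$ for $\mu$-a.e.\ $y$.
\end{theorem}

We record two consequences of standard arguments. Let $\mu$ be ergodic
and hyperbolic of unstable index $k$. We say that a $C^2$ map
$\gamma:\overline Q\to M$ is \emph{good for $\mu$} if, for a positive
measure set of $u\in Q$,
\begin{equation}\label{eq:good}
\gamma(u)\in\cR_\mu\qquad\text{and}\qquad
D\gamma(u)\RR^k=E^u_{\gamma(u)}.
\end{equation}

\begin{lemma}\label{le:holonomy}
If $\gamma$ is good for $\mu$, then $\Leb(B(\mu))>0$. Moreover, there
are $c>0$ and a $C^2$ neighborhood $\cN$ of $\gamma$ such that
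$\Leb\{u\in Q:\gamma'(u)\in B(\mu)\}\ge c$ for all $\gamma'\in\cN$.
\end{lemma}

\begin{proof}
Put $\hat\gamma(u,s)=\phi_s\gamma(u)$ for $|s|<1$. If $u$ satisfies
\eqref{eq:good}, then $\hat\gamma(u,s)\in\cR_\mu$, and $\hat\gamma$ is
an immersion at $(u,s)$. Its tangent space there is $E^u\oplus\RR G$,
which is a complement of $E^s$.

Hence we can find a small ball on which $\hat\gamma$ is an embedding,
and a compact subset of positive measure in its interior whose image
lies in one Pesin block. We may assume that the local strong-stable
manifolds through this image are uniformly transverse to $\hat\gamma$.
These manifolds lie in $B(\mu)$. By (P2), they meet every disk
$C^2$-close to $\hat\gamma$ in a set whose $(k+1)$-volume is bounded
below.

Applying this to the translates of $\hat\gamma$ in a chart gives
$\Leb(B(\mu))>0$, by Fubini's theorem. Applying it to
$(u,s)\mapsto\phi_s\gamma'(u)$ gives the second claim, because $B(\mu)$
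is invariant under the flow.
\end{proof}

\begin{lemma}\label{le:zeroentropy}
Let $\nu$ be an invariant probability with zero entropy, not
necessarily ergodic. There is a Borel set $Z$ with $\nu(Z)=1$ which
meets each set $W^{uu}(y)$ in at most one point.
\end{lemma}

\begin{proof}
Fix $z\in M$. The sum
$\sum_j\nu\{x:|\dist(x,z)-\rho|\le j^{-2}\}$ has a finite integral with
respect to $\rho$, so it is finite for almost every $\rho$. Using balls
with such radii, we construct finite partitions $\xi_l$ of diameter
less than $1/l$ such that
\[
\sum_j\nu\{x:\dist(x,\partial\xi_l)\le j^{-2}\}<\infty .
\]
By the Borel--Cantelli lemma, for $\nu$-a.e.\ $y$ and every
$y'\in W^{uu}(y)$, the points $\phi_{-j}y$ and $\phi_{-j}y'$ lie in the
same atom of $\xi_l$ for all large integers $j$.

Since the entropy is zero, $\xi_l$ is measurable modulo $\nu$ with
respect to $\bigvee_{j\ge J}\phi_j\xi_l$, for every $J$. So there is a
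set of full measure on which, for all $l$ and $J$, the
$\xi_l$-itinerary at times $\le-J$ determines the atom at time $0$. Let
$Z$ be the intersection of the full measure sets just obtained. Two
points of $Z$ in the same set $W^{uu}(y)$ share an atom of every
$\xi_l$, and hence coincide.
\end{proof}

\subsection{Cells and their subdivision}\label{sec:cells}

Fix an integer $r\ge\max\{3,k+1\}$ and $\epsilon>0$.

\begin{definition}
A \emph{cell} is a pair $(\gamma,w)$, where $\gamma:Q\to M$ is $C^r$
and $w:Q\to(0,\infty)$ is $C^{r-1}$, such that
\[
[\gamma]_r\le\epsilon,\qquad\int_Qw=1,\qquad
[w]_{r-1}\le\frac1k\inf w.
\]
\end{definition}

These conditions give $\sup w\le2\inf w$, so $1/2\le w\le2$. The
closure $\cC$ of the set of cells in
$C^2(\overline Q,\RR^{d'})\times C^0(\overline Q)$ is compact, by the
Arzel\`a--Ascoli theorem.

\begin{lemma}[Subdivision Lemma]\label{le:subdivision}
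There is $C_0=C_0(r,k,d')$ with the following property. Let
$g:M\to M$ be a $C^r$ map with $\|Dg\|\le e^\ell$, where $\ell\ge0$.
Let $\epsilon$ be small enough, in terms of $r$ and of an upper bound
for $\|g\|_{C^r}$. Then for every cell $(\gamma,w)$ there are countably
many $C^r$ embeddings $\theta_i:Q\to Q$ such that:
\begin{enumerate}
\item $\|D\theta_i\|\le1/2$, and the sets $\theta_i(Q)$ are disjoint
and cover $Q$ up to a null set.
\item With $q_i=\int_{\theta_i(Q)}w$, each pair
\[
(\gamma_i,w_i)=\big(g\circ\gamma\circ\theta_i,\
q_i^{-1}\,(w\circ\theta_i)\,|\det D\theta_i|\big)
\]
is a cell, called a \emph{child} of $(\gamma,w)$.
\item Let $A=\sup_{u\in Q}\log\max_{0\le j<k}\|\wedge^jDg(\gamma(u))\|$
and define
\[
a_i=\begin{cases}
A+\dfrac{2k^2}{r-1}\,\ell&\text{if }
J\gamma\le\epsilon^ke^{-k\ell}\text{ somewhere in }\theta_i(Q),\\[2mm]
(2k+2)\,\ell&\text{otherwise.}
\end{cases}
\]
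Then the \emph{excesses} $e_i=\max\{0,-\log q_i-a_i\}$ satisfy
$\sum_iq_ie_i^2\le C_0^2$.
\end{enumerate}
\end{lemma}

Roughly speaking, item (3) says that where a cell has very small
$k$-volume, it is cut into no more pieces than the growth of
lower-dimensional volumes requires.

\subsubsection{Choice of the constants}

Fix $G,K,T,\chi$ and a number $0<\delta<\chi/4$. We make the following
choices, in this order:
\begin{itemize}
\item $L>0$ such that $\|D\phi_t\|\le e^{L|t|}$ for all vector fields
$C^1$-close to $G$;
\item $r\ge\max\{3,k+1\}$ such that $2k^2L/(r-1)\le\chi/4$;
\item $p\ge T$ such that $2kLT+1\le\chi p/4$ and $C_0\le\delta p$; we
put $g=\phi_p$ and $\ell=Lp$;
\item a neighborhood $\V$ of $G$ in $\X^\infty(M)$ on which the bound
$L$ is valid and the maps $g$ are bounded in $C^r$;
\item $\epsilon>0$ such that, for all fields in $\V$,
Lemma~\ref{le:subdivision} applies to $g$ and the function $A_p$ varies
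by at most $1$ on each cell.
\end{itemize}
Finally we set
\[
\kappa=\frac\delta{kL},\qquad
\eta=\frac14\,\epsilon^ke^{-(3k+2)\ell}.
\]
For a field in $\V$ and a $k$-plane $E\subset T_xM$, define
\[
\beta(x,E)=\log|\det Dg(x)|_E|-\frac1T\int_0^pA_T(\phi_sx)\,ds
\ \le\ k\ell.
\]

The cocycle $A_t$ is subadditive and $0\le A_t\le kLt$. For
$s\in[0,T)$, cut $[0,p]$ at the times $s+iT$ and apply subadditivity.
Averaging over $s$ gives
\begin{equation}\label{eq:subadd}
A_p(x)\le\frac1T\int_0^pA_T(\phi_sx)\,ds+2kLT.
\end{equation}

\subsubsection{The tree of cells}

Fix a field in $\V$ and a cell $c_0=(\gamma_0,1)$ with $\gamma_0$ an
embedding. We apply Lemma~\ref{le:subdivision} to $c_0$, then to each
of its children, and so on. Almost every $u\in Q$ determines a sequence
of cells $c_n=(\gamma_n,w_n)$ and points $u_n\in Q$. Here $c_{n+1}$ is
the child of $c_n$ whose map $\theta^{(n)}$ has $u_n$ in its image, and
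\[
u_0=u,\qquad u_n=\theta^{(n)}(u_{n+1}).
\]
From now on $q_n$ and $e_n$ denote the mass and the excess of this
child. With $\Theta_n=\theta^{(0)}\circ\dots\circ\theta^{(n-1)}$, we
have
\[
\gamma_n=g^n\circ\gamma_0\circ\Theta_n,\qquad
|\det D\Theta_n|=q_0\cdots q_{n-1}\,w_n.
\]

Regard $(Q,\Leb)$ as a probability space, and let $\cF_n$ be generated
by the sets $\Theta_n(Q)$. By the last formula, the conditional law of
$u_n$ given $\cF_n$ has density $w_n$. The atoms of $\cF_n$ have
diameter at most $2^{-n}\sqrt k$, so these $\sigma$-algebras generate
the Borel sets modulo null sets. We also write
\[
x_n=\gamma_n(u_n)=g^n(x_0),\qquad E_n=D\gamma_n(u_n)\RR^k,\qquad
\beta_n=\beta(x_n,E_n).
\]

\subsection{Expanding states}

For $j\ge1$, let $\cH_j$ be the set of triples
$(\gamma,w,u)\in\cC\times\overline Q$ such that $J\gamma(u)\ge\eta$
and, with $y=\gamma(u)$ and $E=D\gamma(u)\RR^k$,
\begin{equation}\label{eq:hyptime}
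\sum_{i=1}^n\beta(g^{-i}y,Dg^{-i}E)\ge(\chi-2\delta)\,pn
\qquad\text{for }1\le n\le j.
\end{equation}
Put $\cH=\bigcap_j\cH_j$. These conditions are closed, jointly in the
triple and in the vector field. Let $\ev(\gamma,w,u)=\gamma(u)$.

\begin{definition}
An \emph{expanding state} of a field in $\V$ is a probability $\Pi$ on
$\cC\times\overline Q$, with marginal $\hat\Pi$ on $\cC$, such that:
\begin{enumerate}[(S1)]
\item the conditional law of $u$ given $(\gamma,w)$ is $w(u)\,du$;
\item $m=\ev_*\Pi$ is $g$-invariant, and $\phi_s(\supp m)\subset K$ for
all $s\ge0$;
\item $\|D(g^{-j}\circ\gamma)\|\le k\epsilon2^{-j}$ for all $j\ge0$ and
all $(\gamma,w)\in\supp\hat\Pi$;
\item $\Pi(\cH)\ge\kappa$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le:closed}
Let $G_n\to G$ in $\V$, let $\Pi_n$ be an expanding state of $G_n$, and
suppose that $\Pi_n\to\Pi$ weakly. Then $\Pi$ is an expanding state of
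$G$.
\end{lemma}

\begin{proof}
Condition (S1) says that $\int\Phi\,d\Pi=\int\bar\Phi\,d\Pi$ for every
continuous $\Phi$, where
\[
\bar\Phi(\gamma,w)=\int_Q\Phi(\gamma,w,u)\,w(u)\,du.
\]
Since $\bar\Phi$ is continuous, (S1) passes to the limit. So do (S2)
and (S3), because each point in the support of a weak limit is a limit
of points in the supports. For (S4), apply the portmanteau theorem to
$\delta_{G_n}\otimes\Pi_n$ and the jointly closed conditions defining
$\cH$.
\end{proof}

\subsubsection{Expanding points generate expanding states}

\begin{proposition}\label{pr:exist}
Consider the tree of a cell $(\gamma_0,1)$, for a field in $\V$. Let
$X$ be the set of $u\in Q$ such that the forward orbit of $\gamma_0(u)$
lies in $K$ and
\begin{equation}\label{eq:expand}
\limsup_{N\to\infty}\frac1{Np}\sum_{n<N}\beta_n\ge\chi.
\end{equation}
For almost every $u\in X$ there is an expanding state $\Pi$ such that
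every element of $\supp\hat\Pi$ is an accumulation point of the
sequence $(c_n)$.
\end{proposition}

\begin{proof}
\emph{Step 1: two laws of large numbers.} The excess $e_n$ is
$\cF_{n+1}$-measurable, and $\EE(e_n^2\mid\cF_n)\le C_0^2$. The strong
law for martingale differences gives, almost surely,
\begin{equation}\label{eq:excess}
\limsup_N\frac1N\sum_{n<N}e_n\le C_0\le\delta p.
\end{equation}

Next, let $\Phi$ be continuous on $\cC\times\overline Q$ and uniformly
Lipschitz in $u$. Put $Y_n=\Phi(c_n,u_n)-\bar\Phi(c_n)$, so that
$\EE(Y_n\mid\cF_n)=0$. On each atom of $\cF_{n+l}$ the cell $c_n$ is
constant, and $u_n$ varies by at most $2^{-l}\sqrt k$. Hence
$|\EE(Y_nY_{n+l})|\le C_\Phi2^{-l}$. The $Y_n$ are bounded and have
summable correlations, so $N^{-1}\sum_{n<N}Y_n\to0$ almost surely.
Using a countable dense set of functions $\Phi$, we conclude that,
almost surely, every accumulation point of
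\[
\Pi_N=\frac1N\sum_{n=1}^N\delta_{(c_n,u_n)}
\]
satisfies (S1). Fix $u\in X$ for which this and \eqref{eq:excess} hold.

\emph{Step 2: the volume of the cells.} Put
$V_n=J\gamma_n(u_n)/w_n(u_n)$. The chain rule and the formula for the
density of a child give the identity
\[
V_{n+1}=V_n\cdot|\det Dg(x_n)|_{E_n}|\cdot q_n.
\]
Call $n$ \emph{thin} if $J\gamma_n(u_n)\le\epsilon^ke^{-k\ell}$. For
such $n$, Lemma~\ref{le:subdivision}(3), inequality \eqref{eq:subadd}
and the choice of $r$ and $p$ give
\[
-\log q_n\le A_p(x_n)+1+\frac{\chi p}4+e_n
\le\frac1T\int_0^pA_T(\phi_sx_n)\,ds+\frac{\chi p}2+e_n.
\]
Since $A_T\ge0$, the last bound holds for every $n$ once we add
$(2k+2)\ell$ to it. Therefore
\begin{equation}\label{eq:balance}
\log\frac{V_{n+1}}{V_n}\ge\beta_n-e_n-\frac{\chi p}2-
\begin{cases}0&\text{if $n$ is thin,}\\
(2k+2)\ell&\text{otherwise.}\end{cases}
\end{equation}

\emph{Step 3: Pliss times.} By \eqref{eq:expand} and
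\eqref{eq:excess}, the sequence $\beta_n-e_n$ has upper average at
least $(\chi-\delta)p$. It is bounded above by $kLp$. By Pliss's lemma
\cite{Pl}, the integers $n$ such that
\begin{equation}\label{eq:pliss}
\sum_{i=j}^{n-1}(\beta_i-e_i)\ge(\chi-2\delta)\,p\,(n-j)
\qquad\text{for all }0\le j<n
\end{equation}
have upper density at least $\kappa$.

Let $n$ be one of them, and recall that $\chi-2\delta>\chi/2$. Suppose
that some $j<n$ is not thin, and take the largest such $j$. Summing
\eqref{eq:balance} from $j$ to $n-1$ gives
\[
V_n\ge e^{-(2k+2)\ell}\,V_j\ge\frac12\epsilon^ke^{-(3k+2)\ell},
\]
and so $J\gamma_n(u_n)\ge\eta$. If instead all $j<n$ are thin, then
$V_n\ge V_0e^{(\chi/2-2\delta)pn}$, and the same conclusion holds once
$n$ is large. Since $e_i\ge0$, it follows that $(c_n,u_n)\in\cH_n$ for
all large $n$ satisfying \eqref{eq:pliss}.

\emph{Step 4: the limit.} Choose a sequence of values of $N$ which
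realizes the upper density and along which $\Pi_N$ converges to some
$\Pi$. Each $\cH_j$ is closed, so $\Pi(\cH_j)\ge\kappa$ for all $j$.
This gives (S4). The measure $\ev_*\Pi$ is a limit of empirical
measures of $x_0$ under $g$, which gives (S2). Every element of
$\supp\hat\Pi$ is an accumulation point of $(c_n)$. Finally, (S3)
follows from $\|D\theta^{(i)}\|\le1/2$ and the identity
\[
g^{-j}\circ\gamma_n=\gamma_{n-j}\circ\theta^{(n-j)}\circ\dots\circ
\theta^{(n-1)},\qquad j\le n.\qedhere
\]
\end{proof}

\subsubsection{Expanding states contain unstable disks of SRB measures}

\begin{proposition}\label{pr:srb}
Suppose that $G$ satisfies $(H_k)$ on $K$, and let $\Pi$ be an
expanding state of $G$. There is $\mu\in\cP_{\chi-2\delta}(G)$ with the
following property. For every flow-invariant Borel set $Y$ with
$\mu(Y)=1$, there is $(\gamma,w)\in\supp\hat\Pi$ such that
\eqref{eq:good} and $\gamma(u)\in Y$ hold on a positive measure set of
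$u$. In particular, $\gamma$ is good for $\mu$.
\end{proposition}

\begin{proof}
Put
\[
m=\ev_*\Pi,\qquad m_\cH=\ev_*(\Pi|_\cH)\le m,\qquad
\bar m=\frac1p\int_0^p(\phi_s)_*m\,ds.
\]
The measure $\bar m$ is flow-invariant and supported in $K$. It agrees
with $m$ on flow-invariant sets. So $m$-a.e.\ $y$ belongs to $\cR$ and
has $\supp\mu_y\subset K$.

By (S3), for $(\gamma,w)\in\supp\hat\Pi$ the backward images of
$\gamma(\overline Q)$ shrink exponentially. Hence, for every
$y=\gamma(u)\in\cR$,
\begin{equation}\label{eq:inleaf}
\gamma(\overline Q)\subset W^{uu}(y),\qquad
D\gamma(u)\RR^k\subset E^u_y.
\end{equation}
Moreover $\mu_y$ is the same for all $y\in\cR\cap\gamma(\overline Q)$,
because it is determined by the backward averages.

\emph{Step 1: the exponents.} Let $(\gamma,w,u)\in\cH$ and
$y=\gamma(u)\in\cR$. By regularity, $\|\wedge^kDg^n(g^{-n}y)\|$ grows
at the exponential rate $p\sum_{i\le k}\lambda_i(\mu_y)$. Dividing
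\eqref{eq:hyptime} by $pn$ and letting $n\to\infty$ gives
\[
\lambda_{k,T}(\mu_y)\ge\chi-2\delta.
\]
By \eqref{eq:lkT}, also $\lambda_k(\mu_y)>0$.

\emph{Step 2: the entropy.} Let $\cR_0$ be the flow-invariant set of
those $y\in\cR$ for which $\mu_y$ has zero entropy. We claim that
$m_\cH(\cR_0)=0$. We may assume that $\bar m(\cR_0)>0$. The normalized
restriction of $\bar m$ to $\cR_0$ has zero entropy, so
Lemma~\ref{le:zeroentropy} provides a set $Z$ for it. By the definition
of $\bar m$, there is $s$ with $m(\cR_0\setminus\phi_{-s}Z)=0$.

The set $\phi_{-s}Z$ meets each $\gamma(\overline Q)$ in at most one
point. The preimages of that point at which $J\gamma>0$ form a discrete
set. So (S1) gives $m_\cH(\phi_{-s}Z)=0$, and the claim follows.

\emph{Step 3: hyperbolicity.} By Steps 1 and 2 and $(H_k)$, there is
$\cH'\subset\cH$ of full $\Pi|_\cH$-measure on which
$\mu_{\gamma(u)}$ is supported in $K$ and hyperbolic of unstable index
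$k$. On $\cH'$, comparing dimensions in \eqref{eq:inleaf} gives
$D\gamma(u)\RR^k=E^u_{\gamma(u)}$.

By (S1) and Fubini's theorem, for almost every $(\gamma,w,u)\in\cH'$
the map $\gamma$ is good for $\mu_{\gamma(u)}$. By
Lemma~\ref{le:holonomy} these measures have basins of positive volume,
so there are only countably many of them. Hence one of them, say $\mu$,
has $m_\cH(\cR_\mu)>0$. Note that $\bar m|_{\cR_\mu}$ is a positive
multiple of $\mu$.

\emph{Step 4: $\mu$ is SRB.} Suppose not. By (P3) there is a leafwise
null set $Z$ with $\mu(Z)>0$. Replace $Z$ by
$\bigcup_{s\in\QQ}\phi_sZ$, which is still leafwise null. The flow acts
continuously on $L^2(\mu)$, so the new set is invariant modulo $\mu$
under all $\phi_s$. By ergodicity, $\mu(Z)=1$. Thus
$m(\cR_\mu\setminus\phi_{-s}Z)=0$ for some $s$.

On the other hand, $\phi_{-s}Z$ is leafwise null. By \eqref{eq:inleaf},
(S1) and the area formula, we get $m_\cH(\cR_\mu\cap\phi_{-s}Z)=0$.
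These two facts contradict $m_\cH(\cR_\mu)>0$. So
$\mu\in\cP_{\chi-2\delta}(G)$.

Finally, let $Y$ be flow-invariant with $\mu(Y)=1$. Then
$m(\cR_\mu\setminus Y)=0$, so
$\Pi(\cH'\cap\ev^{-1}(\cR_\mu\cap Y))>0$. By (S1), some
$(\gamma,w)\in\supp\hat\Pi$ has a slice of positive Lebesgue measure in
this set.
\end{proof}

\subsubsection{Sequences of SRB measures}

The next proposition contains the compactness needed for both main
theorems.

\begin{proposition}\label{pr:compact}
Suppose that $G$ satisfies $(H_k)$ on $K$. Let $G_n\to G$, with flows
$\phi^n_t$, and let $\mu_n\in\cP_\chi(G_n)$. For each $n$, let $y_n$ be
a point whose leaf $W^{uu}(y_n)$ is as in the last sentence of (P3).
After passing to a subsequence, there is an expanding state $\Pi$ of
$G$ with the following property.

Let $(\gamma,w)\in\supp\hat\Pi$ and let $\cN$ be a $C^2$ neighborhood
of $\gamma$. For all large $n$, there is $\gamma'\in\cN$ such that
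\begin{itemize}
\item $\gamma'$ embeds $Q$ in $\phi^n_t(W^{uu}(y_n))$, for some
$t\ge0$;
\item $\gamma'(u)\in B(\mu_n)$ for almost every $u$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $G_n\in\V$ for all $n$. Let $\gamma_0$ embed $Q$ in
$W^{uu}(y_n)$, on a scale so small that $(\gamma_0,1)$ is a cell. For
almost every $u$, the point $\gamma_0(u)$ lies in
$\cR_{\mu_n}\cap\supp\mu_n$, and the tangent space of $\gamma_0$ there
is $E^u$. So its orbit stays in $K$, and the limit in
\eqref{eq:expand} equals $\lambda_{k,T}(\mu_n)\ge\chi$.

Proposition~\ref{pr:exist} now gives an expanding state $\Pi_n$ of
$G_n$. Each element of $\supp\hat\Pi_n$ is a limit of cells of the tree
of $\gamma_0$, and every cell of that tree has the two properties
listed. Take a subsequence along which $\Pi_n\to\Pi$. By
Lemma~\ref{le:closed}, $\Pi$ is an expanding state of $G$. Every open
set meeting $\supp\hat\Pi$ meets $\supp\hat\Pi_n$ for large $n$, and
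therefore contains a cell of the corresponding tree.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{mthm:finite}]
\emph{Finiteness.} Suppose that $\cP_\chi(G)$ contains a sequence of
distinct measures $\mu_n$. Take $\delta=\chi/5$ and apply
Proposition~\ref{pr:compact} with $G_n=G$. Then apply
Proposition~\ref{pr:srb} to the resulting state. We obtain a measure
$\mu$ and $(\gamma,w)\in\supp\hat\Pi$ with $\gamma$ good for $\mu$. Let
$\cN$ be given by Lemma~\ref{le:holonomy}.

For all large $n$ in the subsequence, there is $\gamma'\in\cN$ with
almost all its points in $B(\mu_n)$. A positive measure set of its
points lies in $B(\mu)$. Hence $\mu_n=\mu$ for all these $n$, which is
a contradiction.

This argument applies to every positive threshold. In particular
$\cP_{\chi/2}(G)$ is finite, so we can fix $\delta\in(0,\chi/4)$ so
small that
\begin{equation}\label{eq:delta}
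\cP_{\chi-2\delta}(G)=\cP_\chi(G).
\end{equation}
From now on we use the constants associated with this $\delta$.

\emph{Basins.} Let $\cB$ be the union of the basins of the measures in
$\cP_\chi(G)$. Let $X$ be the set of points outside $\cB$ whose forward
orbit lies in $K$ and which satisfy $\lambda_{k,T}\ge\chi$. Suppose
that $\Leb(X)>0$.

Fix $x\in X$. Choose integers $N_l\to\infty$ such that the upper limit
defining $\lambda_{k,T}(x)$ is attained along the times $N_lp$. Let
$F_l$ be the span of the $k$ most expanded singular directions of
$Dg^{N_l}(x)$, and let $\pi_l$ be the orthogonal projection onto $F_l$.
We may assume that $F_l$ converges. For every $k$-plane $E$,
\[
|\det Dg^{N_l}(x)|_E|\ge\|\wedge^kDg^{N_l}(x)\|\cdot|\det\pi_l|_E|,
\]
and for almost every $E$ the last factor has a positive limit. So for
almost every $E$,
\[
\limsup_N\frac1{Np}\sum_{n<N}\beta(g^nx,Dg^nE)\ge\chi.
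\]
We apply Fubini's theorem in a chart, first to choose a constant plane
$E$ and then to choose a small cube parallel to it. This gives a cell
$(\gamma_0,1)$, with $\gamma_0$ an embedding, such that
$\gamma_0(u)\in X$ and \eqref{eq:expand} hold on a set $X_0\subset Q$
of positive measure.

For almost every $u\in X_0$, Propositions~\ref{pr:exist} and
\ref{pr:srb} and equality \eqref{eq:delta} show that the maps
$\gamma_n$ accumulate on a map which is good for some
$\mu\in\cP_\chi(G)$. We now use Lemma~\ref{le:holonomy}, the invariance
of $\cB$ and the bound $w_n\ge1/2$. They give $c=c(u)>0$ such that
\[
\Leb\big(\gamma_0^{-1}(\cB)\bigm|\cF_n\big)(u)\ge c/2
\qquad\text{for infinitely many }n.
\]
By martingale convergence, the left side tends almost everywhere to the
indicator function of $\gamma_0^{-1}(\cB)$. Thus $\gamma_0(u)\in\cB$
for almost every $u\in X_0$, contradicting the definition of $X$.
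\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:skeleton}]
Item (1) follows from Theorems~\ref{mthm:finite} and \ref{thm:katok}.

Suppose that item (2) fails. Then there are $G_n\to G$ and
$\mu_n\in\cP_\chi(G_n)$ such that $\mu_n$ is linked to no orbit of the
continuation $\Gamma_n$ of $\Gamma$. For each $\cO_n\in\Gamma_n$, the
set of points $y$ whose leaf $W^{uu}(y)$ has a transverse intersection
with $W^s(\cO_n)$ is flow-invariant. By ergodicity it is $\mu_n$-null.
So we can choose the points $y_n$ of Proposition~\ref{pr:compact}
outside all these sets.

Let $\Pi$ be the resulting state of $G$, and let $\mu$ be given by
Proposition~\ref{pr:srb}. By \eqref{eq:delta} we have
$\mu\in\cP_\chi(G)$, so $\mu$ is linked to some $\cO\in\Gamma$.

For $y\in\cR_\mu$, let $\rho(y)$ be the infimum of the leaf distances
from $y$ to the points where $W^{uu}(y)$ meets $W^s(\cO)$
transversely. It is finite almost everywhere, and then
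$\rho(\phi_{-t}y)\to0$ by (P1). Poincar\'e recurrence gives $\rho=0$
almost everywhere.

Apply Proposition~\ref{pr:srb} to the flow-invariant set
$Y=\{\rho=0\}$. We obtain $(\gamma,w)\in\supp\hat\Pi$ and $u\in Q$ with
$y=\gamma(u)\in Y$ and $J\gamma(u)>0$. By (S3) and (P1), $\gamma$ maps
a neighborhood of $u$ diffeomorphically onto a neighborhood of $y$ in
its leaf. Hence $\gamma$ has a transverse intersection with $W^s(\cO)$
at an interior point.

Compact parts of stable manifolds vary continuously in the $C^1$
topology. So there is a neighborhood $\cN$ of $\gamma$ such that, for
large $n$, every $\gamma'\in\cN$ has a transverse intersection with the
stable manifold of the continuation $\cO_n$ of $\cO$. By
Proposition~\ref{pr:compact}, some such $\gamma'$ lies in a forward
image of $W^{uu}(y_n)$. This contradicts the choice of $y_n$ and proves
item (2).

For the last assertion, take $\Gamma$ as in item (1). The support of
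each measure in $\cP_\chi(G')$ contains an orbit of the continuation of
$\Gamma$, and disjoint supports contain different orbits.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{mcor:three}]
Take $k=1$ and $K=M$. Condition $(H_1)$ holds for every field, by
Lemma~\ref{le:gap}(a). Ergodic SRB measures have positive entropy, and
so they are hyperbolic of unstable index $1$. Thus $\cP_\chi(G)$
consists of all ergodic SRB measures with $\lambda_1\ge\chi$, and it is
finite.

Apply Theorem~\ref{mthm:finite} to all rational thresholds. It shows
that almost every $x$ with $\lambda(x)>0$ lies in some $B(\mu)$ with
$\lambda_1(\mu)\ge\lambda(x)$. Conversely, for $x\in B(\mu)$,
subadditivity gives
$\lambda(x)\le t^{-1}\int\log\|D\phi_t\|\,d\mu$ for every $t>0$. Hence
$\lambda(x)\le\lambda_1(\mu)$, which proves item (1).

Item (2) is Theorem~\ref{mthm:skeleton}(2) applied to the empty
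skeleton.

If $x\in B(\mu)$, then $\supp\mu\subset\omega(x)$. So, by
Theorem~\ref{mthm:finite}, each $\chi$-chaotic attractor contains the
support of a measure in $\cP_\chi(G)$. Item (3) follows by covering
$\cK$ with finitely many of the neighborhoods given by
Theorem~\ref{mthm:skeleton}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mcor:diffeo}]
The suspension of $f$ with roof $1$ satisfies $(H_k)$, by
Lemma~\ref{le:gap}(a) or (c). For an integer $n$, the derivative
$D\phi_n(x,s)$ equals $Df^n(x)\oplus1$ up to uniformly bounded changes
of basis. Let $A^f_n$ be the analogue of $A_n$ for $f$. By
subadditivity, as in \eqref{eq:subadd}, there is $C$ such that for
every integer $T\ge p$,
\[
A_T(x,s)\le\frac1p\sum_{i<T}A^f_p(f^ix)+C.
\]
Also, $\|\wedge^kD\phi_n(x,s)\|$ is at least a constant times
$\|\wedge^kDf^n(x)\|$. Therefore
$\lambda_{k,T}(x,s)\ge\lambda_{k,p}(x)-C/T$.

Take $T\ge2C/\chi$ and apply Theorem~\ref{mthm:finite} with threshold
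$\chi/2$. Ergodic hyperbolic SRB measures of the suspension, and their
basins, correspond to those of $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mcor:sectional}]
Take $K=\overline U$ and $k=\dim E^{cu}-1$, so that $(H_k)$ holds by
Lemma~\ref{le:gap}(d). Sectional-hyperbolicity persists, with uniform
constants, for $G'$ near $G$. The ergodic physical measures of $G'$ in
$U$ are its ergodic SRB measures there \cite[Theorem 3.2]{Ar}, and they
are hyperbolic of unstable index $k$.

Let $s_1\ge\dots\ge s_{k+1}$ be the singular values of $D\phi_T$ on
$E^{cu}$. Sectional expansion gives $s_ks_{k+1}\ge ce^{\theta T}$ with
$c,\theta>0$, so $s_k\ge1$ for large $T$. By domination,
$A_T\le\log(s_1\cdots s_{k-1})+C$. Hence
\[
\log|\det D\phi_T|_{E^{cu}}|-A_T\ge\theta T-C'.
\]
Fix $T$ large and put $\chi=\theta/2$. Integrating this inequality
shows that $\cP_\chi(G')$ is the set of all ergodic physical measures
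of $G'$ in $U$.

Suppose that two of them are linked to the same periodic orbit $\cO$.
By the Inclination Lemma and (P3), each has center-unstable disks
arbitrarily $C^1$-close to a fixed disk of $W^u(\cO)$, with almost
every point in its basin. The strong-stable leaves of the attracting
set have uniform size and absolutely continuous holonomy. So the two
basins intersect, and the measures coincide. This is the argument used
in \cite[\S3.3]{Ar} near an equilibrium.
Theorem~\ref{mthm:skeleton} now gives
$\#\cP_\chi(G')\le\#\cP_\chi(G)$.

An ergodic physical measure whose support contains no equilibrium is
the physical measure of a hyperbolic attractor
\cite[Proposition 3.3]{Ar}. Hyperbolic attractors persist, so $G'$ has
at least as many such measures as $G$. Subtracting gives the second
assertion.
\end{proof}

\section{Proof of the Subdivision Lemma}\label{sec:subdivision}

In this section $C$ denotes constants depending only on $r$, $k$ and
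$d'$. A semialgebraic set or map has \emph{bounded complexity} if it is
described by at most $C$ polynomials of degree at most $C$. This class
is stable under first-order definitions of bounded length, and its sets
have at most $C$ connected components \cite{BCR}.

\subsection{Semialgebraic tools}

We use the Algebraic Lemma of Yomdin and Gromov in the following form;
see \cite{Gr,Bu08} and \cite[Theorem 1]{BN}.

\begin{theorem}\label{thm:YG}
Let $X\subset[0,1]^n$, with $n\le k+d'$, be a semialgebraic set of
dimension $j$ and of bounded complexity. Then $X$ is the union of the
images of at most $C$ semialgebraic $C^r$ maps $(0,1)^j\to X$. These
maps have bounded complexity, and their derivatives of order at most
$r$ are bounded by $C$.
\end{theorem}

The next estimate is a version of the bounds of Vitushkin and Yomdin
\cite{YC}. We include its proof. Let $\mathcal Z$ be the partition of
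$\RR^{d'}$ into half-open unit cubes with integer vertices.

\begin{lemma}\label{le:count}
Let $P:\RR^k\to\RR^{d'}$ be a polynomial map of degree less than $r$,
let $B\ge1$, and put
\[
Y=\{u\in\overline Q:\|\wedge^jDP(u)\|\le B\text{ for }1\le j\le k\}.
\]
Then $P(Y)$ meets at most $CB$ cubes of $\mathcal Z$.
\end{lemma}

\begin{proof}
The set $S=P(Y)$ is compact and has bounded complexity. For
$I\subset\{1,\dots,d'\}$, let $\pi_I$ be the projection onto the
coordinates in $I$. Consider the closed unit cubes with vertices in
$\ZZ^{d'}+v$, where $v\in[0,1]^{d'}$.

Suppose that one of these cubes meets $S$, and take a face of least
dimension which meets $S$. Its affine span is $\pi_I^{-1}(\zeta)$ for
some $I$ and some $\zeta\in\ZZ^I+\pi_Iv$. Since $S$ misses the relative
boundary of the face, a whole component of $S\cap\pi_I^{-1}(\zeta)$
lies in the face. Each such slice has at most $C$ components. So the
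number of cubes meeting $S$ is at most
\[
C\sum_I\#\big(\pi_IS\cap(\ZZ^I+\pi_Iv)\big).
\]
The mean of this expression over $v$ is $C\sum_I\Leb(\pi_IS)$, where
the empty set $I$ contributes at most $1$ to the sum.

The terms with $\#I>k$ vanish. Let $1\le j=\#I\le k$. For each point of
$\pi_IS$, select its lexicographically smallest preimage in $Y$. The
selected points form a set of bounded complexity and of dimension at
most $j$. By Theorem~\ref{thm:YG}, its $j$-volume is at most $C$. The
area formula then gives $\Leb(\pi_IS)\le CB$.

Hence, for some $v$, at most $CB$ of the shifted cubes meet $S$. Each
of them meets at most $C$ cubes of $\mathcal Z$.
\end{proof}

\subsection{Construction of the children}

\begin{proof}[Proof of Lemma~\ref{le:subdivision}]
For a cube $c\subset Q$, let $h_c:Q\to c$ be the homothety onto $c$,
and let $|c|$ be its volume. Call $u\in Q$ \emph{thin} if
$J\gamma(u)\le\epsilon^ke^{-k\ell}$.

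\emph{Step 1: charts.} Extend $g$ to a neighborhood of $M$ by composing
it with the normal projection, and put $F=\epsilon^{-1}g\circ\gamma$.
In the chain rule for $\partial^\alpha(g\circ\gamma)$, every term other
than $Dg\,\partial^\alpha\gamma$ contains at least two derivatives of
$\gamma$ as factors. Hence $[F]_r\le2e^\ell$ for small $\epsilon$.

Cut $Q$ into $n^k$ equal open cubes, where $n=\lceil e^{\ell/r}\rceil$.
For each such cube $b$, the derivatives of order $r$ of $F\circ h_b$
are bounded by $2$. Let $P_b$ be the Taylor polynomial of $F\circ h_b$
of degree $r-1$ at the center of $Q$. Then
\begin{equation}\label{eq:taylor}
\|F\circ h_b-P_b\|_{C^r}\le C.
\end{equation}

For $Z\in\mathcal Z$, put $X_{b,Z}=Q\cap P_b^{-1}(Z)$. We discard these
sets when their dimension is less than $k$. For the others, we apply
Theorem~\ref{thm:YG} to the graph of $P_b$ over $X_{b,Z}$, translated
into the unit cube. We obtain at most $C$ maps $\psi':Q\to X_{b,Z}$ of
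bounded complexity. Their images cover $X_{b,Z}$, and they satisfy
$[\psi']_r\le C$ and $[P_b\circ\psi']_r\le C$. We call the maps
$\psi=h_b\circ\psi'$ \emph{charts}. By \eqref{eq:taylor},
\begin{equation}\label{eq:chart}
[\psi]_r\le C,\qquad[F\circ\psi]_r\le C.
\end{equation}

\emph{Step 2: the number of charts.} At a thin point we have
$\|\wedge^jDF\|\le Ce^A$ for $j<k$, and
\[
\|\wedge^kDF\|\le e^{k\ell}\epsilon^{-k}J\gamma\le1\le e^A.
\]
By \eqref{eq:taylor}, the singular values of $DP_b$ and of
$D(F\circ h_b)$ differ by at most $C$. So $\|\wedge^jDP_b\|\le Ce^A$
for all $j\le k$, at the points corresponding to thin points. At
arbitrary points the same bound holds with $e^{k\ell}$ in place of
$e^A$.

By Lemma~\ref{le:count}, the number of charts whose image contains a
thin point, and the total number of charts, are respectively at most
\begin{equation}\label{eq:numbers}
N_1=Ce^{A+k\ell/r},\qquad N_2=Ce^{k\ell+k\ell/r}.
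\end{equation}

\emph{Step 3: removing the overlaps.} For each chart $\psi$, put
$\rho_\psi=(w\circ\psi)\det D\psi$. By \eqref{eq:chart}, we have
$\|\rho_\psi\|_{C^{r-1}}\le C$. The sets $h_b(X_{b,Z})$ are disjoint,
each of them has at most $C$ charts, and a point has at most $C$
regular preimages under each chart. The area formula gives
\begin{equation}\label{eq:mass}
\sum_\psi\int_Q|\rho_\psi|\le C.
\end{equation}

Order the charts of each set $h_b(X_{b,Z})$. Let $D_\psi\subset Q$
consist of the regular points $u$ of $\psi$ such that $\psi(u)$ is
attained neither at a regular point of an earlier chart, nor at a
lexicographically smaller regular point of $\psi$. The set $D_\psi$ has
bounded complexity, and $\psi$ is injective on it. The sets
$\psi(D_\psi)$ are disjoint. By Sard's theorem they cover $Q$ up to a
null set.

\emph{Step 4: a stopping rule.} By \eqref{eq:chart}, there is
$s_0\in(0,1)$, depending only on $r,k,d'$, such that every cube $c$ of
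side at most $s_0$ satisfies
\[
[F\circ\psi\circ h_c]_r\le1,\qquad\|D(\psi\circ h_c)\|\le1/2.
\]
Call an open dyadic cube $c$ \emph{admissible} for $\psi$ if its side
is at most $s_0$, it is contained in $D_\psi$, and
\[
[\rho_\psi\circ h_c]_{r-1}\le\frac1k\inf_c|\rho_\psi|.
\]
Almost every point of $D_\psi$ is an interior point, and $\rho_\psi$
does not vanish on $D_\psi$. So the maximal admissible cubes partition
$D_\psi$ up to a null set.

We define the $\theta_i$ to be the maps $\psi\circ h_c$, where $\psi$
is a chart and $c$ is a maximal admissible cube for it. Item (1) is
then clear. Item (2) holds because
$g\circ\gamma\circ\theta_i=\epsilon F\circ\psi\circ h_c$, and because
$w_i$ is a constant multiple of $\rho_\psi\circ h_c$. Note that
$q_i=\int_c|\rho_\psi|$.

\emph{Step 5: the mass of the small children.} Let $\Psi$ be any set of
at most $N$ charts, where $N\ge1$, and put $N^*=N^{1+k/(r-1)}$. We
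claim that the children coming from $\Psi$ satisfy
\begin{equation}\label{eq:tail}
\sum\{q_i:\ q_i<e^{-z}/N^*\}\le Ce^{-z/(k+1)}
\qquad\text{for all }z\ge0.
\end{equation}

Let $j_0$ be the least integer with $2^{-j_0}\le s_0$ and
$2^{-j_0(r-1)}\le1/N$. Then $N2^{j_0k}\le CN^*$. Let $\psi\in\Psi$, and
let $c$ be a dyadic cube of side $2^{-j_0}$. The derivatives of order
$r-1$ of $\rho_\psi\circ h_c$ are at most $C/N$. So this function lies
within $C/N$, in the $C^{r-1}$ norm, of a polynomial of degree at most
$r-2$. All norms on such polynomials are equivalent, and hence
\[
\|\rho_\psi\circ h_c\|_{C^{r-1}}\le M_{\psi,c}:=
C\Big(\frac1{|c|}\int_c|\rho_\psi|+\frac1N\Big).
\]
By \eqref{eq:mass} and $\#\Psi\le N$,
\begin{equation}\label{eq:sumM}
\sum_{\psi\in\Psi}\sum_c|c|\,M_{\psi,c}\le C.
\end{equation}

Let $j\ge0$. Consider the dyadic cubes $c'\subset c$ of side
$2^{-j_0-j}$ which meet $D_\psi$ and are not admissible. They are of
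two kinds.
\begin{itemize}
\item The cube $c'$ meets $\partial D_\psi$. The set
$Q\cap h_c^{-1}(\partial D_\psi)$ has bounded complexity and dimension
less than $k$. By Theorem~\ref{thm:YG}, there are at most
$C2^{j(k-1)}$ such cubes, so their total volume is at most
$C2^{-j}|c|$.
\item The cube $c'$ is contained in $D_\psi$. Since
$[\rho_\psi\circ h_{c'}]_{r-1}\le2^{-j}M_{\psi,c}$, the failure of
admissibility gives $\inf_{c'}|\rho_\psi|\le k2^{-j}M_{\psi,c}$. Hence
$\sup_{c'}|\rho_\psi|\le2k2^{-j}M_{\psi,c}$.
\end{itemize}
For each kind, the integral of $|\rho_\psi|$ over the union of these
cubes is at most $C2^{-j}|c|M_{\psi,c}$.

Every maximal admissible cube of side less than $2^{-j_0-j}$ lies in a
cube $c'$ of one of these two kinds. By \eqref{eq:sumM}, the
corresponding children have total mass at most $C2^{-j}$. The remaining
children come from cubes of side at least $2^{-j_0-j}$, so there are at
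most $N2^{(j_0+j)k}\le CN^*2^{jk}$ of them. The left side of
\eqref{eq:tail} is therefore at most
\[
C2^{-j}+C2^{jk}e^{-z}.
\]
Choosing $2^j$ comparable to $e^{z/(k+1)}$ proves the claim.

\emph{Step 6: conclusion.} Integrating the tail bound \eqref{eq:tail}
shows that
\[
\sum_iq_i\max\{0,-\log q_i-\log N^*\}^2\le C,
\]
where the sum is over the children coming from $\Psi$. We apply this to
the two families counted in \eqref{eq:numbers}. Since $r\ge k+1$ and
$A\le(k-1)\ell$, we have
\[
\log N_1^*\le A+\frac{2k^2}{r-1}\ell+C,\qquad
\log N_2^*\le(2k+2)\ell+C.
\]
If $\theta_i(Q)$ contains a thin point, then the child comes from the
first family. Every child comes from the second. This proves item (3)
and completes the proof of the lemma.
\end{proof}

\end{document}
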